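\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\MTh}{\mathrm{MTh}}
\newcommand{\Mock}{\mathrm{Mock}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\osp}{\mathrm{osp}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\sdim}{\operatorname{sdim}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
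\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A characterization of meromorphic theta functions\\ and of affine superdenominators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section*{Abstract}
We find all meromorphic functions that have the elliptic transformation properties of a theta function and are annihilated by the Laplace operator. The lattice may have any signature, and nothing is assumed about the poles. These functions are parametrized by the Steinberg module of the orthogonal group, and they are exactly the linear combinations of mock theta functions that are modular without modification. We also prove a converse to the denominator identities: those among them that are quotients of Jacobi theta functions all come from affine Lie superalgebras.

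\section{Introduction}
Kronecker's function is the meromorphic continuation of the double series
\begin{equation}\label{e0.1}
K(\tau,x,y)=\Big(\sum_{m,n\geq 0}-\sum_{m,n<0}\Big)q^{mn}e^{2\pi i(nx+my)},\qquad 0<\Im x,\ \Im y<\Im\tau,
\end{equation}
where $q=e^{2\pi i\tau}$. Write $\vt(x)=\vt_{11}(\tau,x)$ for the odd Jacobi theta function. Then $K$ has two more expressions (see \cite{Za}, \cite{KW1}):
\begin{equation}\label{e0.2}
K=\frac{i}{2\pi}\,\frac{\vt'(0)\vt(x+y)}{\vt(x)\vt(y)}=\Phi(x,y)-\Phi(-y,-x),\qquad
\Phi(x,y)=\sum_{n\in\ZZ}\frac{q^{n^2}e^{2\pi in(x+y)}}{1-e^{2\pi ix}q^n}.
\end{equation}
So $K$ is a theta series of an indefinite lattice, an infinite product, and a difference of two mock theta functions. Each of the last two becomes modular only after the non-holomorphic modification of Zwegers \cite{Z}, but their difference needs none.

The second equality in (\ref{e0.2}) is the denominator identity of the affine Lie superalgebra $\widehat{s\ell}_{2|1}$. There is such an identity for every affine Lie superalgebra with non-zero dual Coxeter number. For Lie algebras these are the Macdonald identities \cite{M}. For superalgebras they were conjectured by Kac and Wakimoto \cite{KW1} and proved by Gorelik \cite{G} and Reif \cite{R}. Other modular combinations of mock theta functions come from the level one modules over $\widehat{\osp}_{M|N}$ \cite{GK}, \cite{KW2}.

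Theta functions of a positive definite lattice can be defined as the holomorphic functions satisfying two elliptic transformation laws and the Laplace equation \cite{KP}, \cite{K}. In \cite{KW3} Kac and Wakimoto found a similar description of the modified mock theta functions of rank one, with the poles prescribed in advance. Their axioms turned out to have a few extra solutions. These are meromorphic, and they are the superdenominators of $\widehat{s\ell}_{2|1}$ and $\widehat{\osp}_{3|2}$, together with some twists of the latter. This raises two questions.
\begin{enumerate}
\item[(1)] Which meromorphic functions satisfy the axioms of a theta function? Equivalently, as we shall see, which combinations of mock theta functions are modular as they stand?
\item[(2)] Does every such function that is an infinite product come from a Lie superalgebra?
\end{enumerate}

Here we answer both questions in all ranks and signatures. Let $L$ be an integral lattice of signature $(\ell-r,r)$. We show that the space of meromorphic theta functions of $L$ is zero if $\QQ L$ has no isotropic subspace of dimension $r$, and that otherwise it is
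\[ \St\otimes\CC[L^*/L], \]
where $\St$ is the top homology of the Tits building of $\QQ L$. We give an explicit basis. The axioms force the poles to be simple and to lie on rational isotropic hyperplanes, and they force modular invariance. The answer to (2) is yes: up to the obvious changes of variables, a quotient of Jacobi theta functions that satisfies the Laplace equation is a product of affine superdenominators. In particular, this one equation produces the exceptional superalgebras $F(4)$ and $G(3)$.

Our basis consists of indefinite theta series. For $r=1$ they were introduced by G\"ottsche and Zagier \cite{GZ}; see also \cite[Chapter 2]{Z}. For $r>1$ they are degenerate cases of the series in \cite{ABMP}, \cite{N}. For $GL_n$, products of Kronecker--Eisenstein functions are known to satisfy the relations of modular symbols \cite{BCG}. These works construct functions. As far as we know, the statement that there are no others is new.

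In the positive definite case, question (2) is close to known results. Gritsenko, Skoruppa and Zagier \cite{GSZ} asked whether all theta blocks of singular weight come from root systems, and Wang \cite{W} proved that they do; see also \cite{AK}, and \cite{BS} for the underlying reflection groups. Our contribution is the case with poles. It uses Serganova's classification of generalized root systems \cite{S}. That these systems give product eigenfunctions of Laplace type operators is a starting point of \cite{SV}; we go in the opposite direction.

Section 1 contains the definition of meromorphic theta functions and the known examples. In Section 2 we construct the series $\Theta_{f,\varphi}$ and state Theorems \ref{tA}, \ref{tB} and \ref{tC}. Section 3 reduces the first two theorems to Lemmas \ref{L1}--\ref{L5}, which are proved in Section 4.

\section{Theta functions of indefinite lattices}
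Let $V$ be a vector space over $\QQ$ of dimension $\ell$ with a non-degenerate symmetric bilinear form $(\,.\,|\,.\,)$ of signature $(\ell-r,r)$. We write $|\al|^2=(\al|\al)$ and identify $V$ with $V^*$. A subspace is \emph{isotropic} if the form vanishes on it identically. A \emph{lattice} in a rational vector space is the $\ZZ$-span of a basis. A lattice $L\subset V$ is \emph{integral} if it is contained in its dual $L^*$.

Put $\fh=\CC\otimes V$ and $X=\{(\tau,z)\mid \Im\tau>0,\ z\in\fh\}$. Let $\nabla$ and $\nabla^2$ be the gradient and the Laplacian in $z$ with respect to the form, and let
\begin{equation}\label{e1.1}
D=4\pi i\frac{\partial}{\partial\tau}-\nabla^2,\qquad e_\al=e^{\pi i|\al|^2\tau+2\pi i(\al|z)}\quad(\al\in V).
\end{equation}
Then $De_\al=0$. For $\al\in V$ and a function $F$ on $X$ put
\begin{equation}\label{e1.2}
(p_\al F)(\tau,z)=F(\tau,z+\al),\qquad (t_\al F)(\tau,z)=e_\al\, F(\tau,z+\tau\al).
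\end{equation}
Both $p$ and $t$ are actions of the additive group $V$. They commute with $D$, and $p_\be t_\al=e^{2\pi i(\al|\be)}t_\al p_\be$. We call the functions $t_\al p_\be F$ the \emph{translates} of $F$.

\begin{definition}\label{d1}
A meromorphic theta function of an integral lattice $L\subset V$ is a meromorphic function $F$ on $X$ such that
\begin{enumerate}
\item[(i)] $p_\al F=F$ for $\al\in L$;
\item[(ii)] $t_\al F=F$ for $\al\in L$;
\item[(iii)] $DF=0$.
\end{enumerate}
These functions form a space $\MTh(L)$. We denote by $\MTh(V)$ the union of these spaces over all $L$.
\end{definition}

The space $\MTh(V)$ is closed under taking translates. We call $F$ \emph{periodic} if (i) holds for some lattice.

\begin{remark}\label{r1.2}
If $r=0$ and $F$ is holomorphic, then $e^{2\pi it}F$ is a theta function of degree $1$ in the sense of \cite[Definition 1.2]{KW3}. Any non-zero degree $m$ reduces to degree $1$ on multiplying the form by $m$. A signed theta function of $L$ is an ordinary one of $2L$. So we need neither degrees nor signs.
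\end{remark}

\begin{remark}\label{r1.3}
Suppose that $p_\ga F=t_\ga F=F$, and that $g(s)=F(\tau,z+s\ga)$ is a well defined non-zero meromorphic function of $s\in\CC$. Then
\[ g(s+1)=g(s),\qquad g(s+\tau)=e^{-\pi i|\ga|^2(\tau+2s)-2\pi i(\ga|z)}g(s). \]
By the argument principle, the number of zeros minus the number of poles of $g$ in a period parallelogram is $|\ga|^2$. If $|\ga|^2=0$ and $g$ is entire, then the Fourier expansion of $g$ shows that $(\ga|z)\in\ZZ\tau+\ZZ$.
\end{remark}

For $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\ZZ)$ put, using the principal branch of the square root,
\[ (F|_A)(\tau,z)=(c\tau+d)^{-\ell/2}e^{-\frac{\pi ic|z|^2}{c\tau+d}}F\Big(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d}\Big). \]
This operation preserves the equation $DF=0$ \cite[Lemma 13.2]{K}, and a direct computation gives
\begin{equation}\label{e1.3}
p_\ga(F|_A)=e^{-\pi iac|\ga|^2}(t_{-c\ga}p_{a\ga}F)|_A,\qquad
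t_\ga(F|_A)=e^{-\pi ibd|\ga|^2}(t_{d\ga}p_{-b\ga}F)|_A.
\end{equation}
Hence it preserves $\MTh(V)$. Also, if $F\in\MTh(V)$ and $N\in\QQ_{>0}$, then $F(N\tau,z)$ is a meromorphic theta function for the form $N^{-1}(\,.\,|\,.\,)$. A \emph{conjugate} of $F$ is a function obtained from $F$ by finitely many operations of these two kinds, translations (\ref{e1.2}), and isometries.

Let $\EE=\QQ\tau+\QQ$, viewed as a two-dimensional space of functions of $\tau$, and let $\La_0=\ZZ\tau+\ZZ\subset\EE$. A \emph{rational hyperplane} with \emph{normal} $\al\in V\setminus 0$ is a subset of $X$ given by an equation $(\al|z)=s$ with $s\in\EE$. Conjugation acts on rational hyperplanes by shifting the origin by elements of $\EE\otimes V$ and by applying $GL_2^+(\QQ)$ to $\EE$. All these transformations occur, since $SL_2(\ZZ)$ and the matrices $\mathrm{diag}(N,1)$ generate $GL_2^+(\QQ)$.

\begin{definition}\label{d2}
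A theta quotient is a function
\begin{equation}\label{e1.4}
F=g(\tau)\,e^{2\pi i(\rho|z)}\prod_{j=1}^k\vt\big((\al_j|z)+s_j\big)^{n_j}
\qquad(\rho\in V,\ \al_j\in V\setminus 0,\ s_j\in\EE,\ n_j\in\ZZ),
\end{equation}
where $g\neq0$ is meromorphic, such that the normals of the rational hyperplanes in the divisor of $F$ span $V$.
\end{definition}

\begin{example}\label{x1}
Let $B\subset V$ be a basis of an isotropic subspace, and let $M\subset V$ be a finitely generated positive definite subgroup with $V=\QQ M\oplus\QQ B$. For $\la\in V$ orthogonal to $B$, the \emph{mock theta function}
\[ \Theta_{\la;B}=\sum_{\al\in M}t_\al\,\frac{e_\la}{\prod_{\be\in B}(1-e_{-\be})} \]
is meromorphic on $X$ and is annihilated by $D$ \cite[Section 2]{KW3}. It is periodic, but (ii) is guaranteed only for $\al\in M$. We denote by $\Mock(V)$ the span of the translates of all these functions, for all $B$, $M$ and $\la$.
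\end{example}

\begin{example}\label{x2}
Let $V$ have a basis $\be,\be'$ with $|\be|^2=|\be'|^2=0$ and $(\be|\be')=1$. Put $x=(\be|z)$ and $y=(\be'|z)$, so that $\nabla^2=2\partial_x\partial_y$. By (\ref{e0.1}) and (\ref{e0.2}), $K$ lies in $\MTh(\ZZ\be+\ZZ\be')$ and in $\Mock(V)$, and $K|_A=K$ for all $A\in SL_2(\ZZ)$. Its poles are simple and lie on $x\in\La_0$ and $y\in\La_0$. Its residue on $x=0$ is a non-zero constant.
\end{example}

\begin{example}\label{x3}
Let $\fg$ be a finite-dimensional simple Lie algebra or superalgebra with non-degenerate Killing form, and let $\widehat\fg$ be an untwisted or twisted affinization of $\fg$. Its \emph{superdenominator} is
\[ \widehat R=e^{\widehat\rho}\prod_{\al>0}(1-e^{-\al})^{\sdim\widehat\fg_\al}, \]
where the Weyl vector $\widehat\rho$ is chosen isotropic. It is annihilated by $D$, taken for a suitable multiple of the Killing form. This follows by applying the Casimir operator to the trivial module as in \cite[Chapter 10]{K}, or from the denominator identity \cite{G}, \cite{R}. By the product formula for $\vt$, the function $\widehat R$ is a theta quotient. Hence it is a meromorphic theta function (see Lemma \ref{L4}). We need the following cases.

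(a) If $\widehat\fg$ is untwisted, then $\widehat R$ is a function of $\tau$ times $\prod_{\al}\vt(\al(z))^{\sdim\fg_\al}$, where $\al$ runs over the positive roots of $\fg$.

(b) For $E_6^{(2)}$ and $D_4^{(3)}$ put $\kappa=2$ and $3$ respectively. The divisor of $\widehat R$ consists of the hyperplanes $\al(z)\in\La_0$ for the short roots, and $\al(z)\in\kappa\ZZ\tau+\ZZ$ for the long roots, of $F_4$ and $G_2$ respectively.

(c) Let $J\subset\frac12\La_0$ be a union of $|J|$ cosets of $\La_0$, where $0\leq|J|\leq4$. In coordinates $u_1,\dots,u_m,v_1,\dots,v_n$ let $\cD(m,n;J)$ be the divisor with simple poles on $u_i\pm v_j\in\La_0$ and simple zeros on
\[ u_i\pm u_j\in\La_0,\quad v_i\pm v_j\in\La_0\quad(i<j),\qquad u_i\in J,\qquad v_j\in\tfrac12\La_0\setminus J. \]
For $J=\emptyset$, $m\neq n+1$, this is the divisor of $\widehat R$ for $\widehat\osp_{2m|2n}$. For $J=\La_0$ it is that for $\widehat\osp_{2m+1|2n}$. For $J=(\ZZ+\frac12)\tau+\frac12\ZZ$ and $m<n$, $n\geq 2$, it is that for $s\ell_{2m|2n}^{(2)}$.
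\end{example}

\section{Meromorphic theta functions}
Until the statement of the theorems, suppose that $V$ has an isotropic subspace of dimension $r$. A \emph{frame} is a sequence $f=(\be_1,\be_1',\dots,\be_r,\be_r')$ in $V$ with
\[ (\be_i|\be_j)=(\be_i'|\be_j')=0,\qquad (\be_i|\be_j')=\delta_{ij}. \]
Its orthogonal complement is positive definite. To $f$ we attach the following function on $\RR\otimes V$:
\begin{equation}\label{e2.1}
w_f(\xi)=\prod_{i=1}^r\frac{\sign(\be_i|\xi)+\sign(\be_i'|\xi)}{2}.
\end{equation}
Let $\cS(V)$ be the span of the characteristic functions $1_{\la+L}$ of the cosets of all lattices in $V$. For $\varphi\in\cS(V)$ put
\begin{equation}\label{e2.2}
\Theta_{f,\varphi}(\tau,z)=\sum_{v\in V}\varphi(v)\,w_f\Big(v+\frac{\Im z}{\Im\tau}\Big)\,e_v.
\end{equation}
Let $(t_\al\varphi)(v)=\varphi(v-\al)$ and $(p_\al\varphi)(v)=e^{2\pi i(\al|v)}\varphi(v)$. Comparing terms, we get
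\begin{equation}\label{e2.3}
t_\al\Theta_{f,\varphi}=\Theta_{f,t_\al\varphi},\qquad p_\al\Theta_{f,\varphi}=\Theta_{f,p_\al\varphi}.
\end{equation}

Let $M$ be a lattice in the orthogonal complement of $f$, and let $L_f$ be generated by $M$ and the vectors of $f$. Then
\begin{equation}\label{e2.4}
\Theta_{f,1_{L_f}}=\prod_{i=1}^rK\big(\tau,(\be_i|z),(\be_i'|z)\big)\cdot\sum_{v\in M}e_v.
\end{equation}
Indeed, this is (\ref{e0.1}) when all the numbers $\Im(\be_i|z)/\Im\tau$ and $\Im(\be_i'|z)/\Im\tau$ lie between $0$ and $1$. Applying $t_\al$ for $\al\in L_f$, we get it whenever none of them is an integer. For any one lattice $L$, the functions $t_\al p_\be1_L$ span $\cS(V)$. So every series (\ref{e2.2}) converges absolutely when $\Im z/\Im\tau$ avoids a locally finite union of rational affine hyperplanes, and it extends to an element of $\MTh(V)$.

A \emph{chamber} is a flag $\Gamma_1\subset\dots\subset\Gamma_r$ of isotropic subspaces of $V$ with $\dim\Gamma_i=i$. The chambers are the maximal simplices of the Tits building of $V$. The \emph{Steinberg module} $\St(V)$ is the top reduced homology of the building. Explicitly, it consists of the finite $\CC$-linear combinations of chambers that become zero when the $i$-th subspace is forgotten, for each $i$. For $r=0$ it is $\CC$.

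Fix a maximal positive definite subspace $V^+\subset\RR\otimes V$ and an orientation of the quotient by $V^+$. A negative semidefinite subspace of dimension $r$ is complementary to $V^+$, so it acquires an orientation. For a frame $f$ let
\begin{equation}\label{e2.5}
[f]=\sum\ep(\ga_1,\dots,\ga_r)\,\big(\QQ\ga_1\subset\QQ\ga_1+\QQ\ga_2\subset\cdots\big).
\end{equation}
The sum is over the $2^rr!$ sequences that contain one vector from each pair $\be_i,\be_i'$, and $\ep=\pm1$ is the orientation of the sequence. The sign $\ep$ changes under a transposition. It also changes when $\be_i$ is replaced by $\be_i'$, as the path $(1-s)\be_i-s\be_i'$, $0\le s\le1$, shows. So $[f]\in\St(V)$; it is the fundamental class of an apartment.

We call $f$ \emph{adapted} to a chamber $C=(\Gamma_i)$ if $\be_1',\dots,\be_i'$ span $\Gamma_i$ for each $i$. Rescaling the vectors of a frame changes $w_f$ and $[f]$ at most by a sign. By the Solomon--Tits theorem \cite[Theorem 4.73]{AB}, the classes $[f]$ of the frames adapted to a fixed chamber, taken up to rescaling, form a basis of $\St(V)$.

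We can now state the results.

\begin{theorem}\label{tA}
\begin{enumerate}
\item[(a)] If $V$ has no isotropic subspace of dimension $r$, then $\MTh(V)=0$.
\item[(b)] Otherwise there is an isomorphism
\[ \St(V)\otimes\cS(V)\ \xrightarrow{\ \sim\ }\ \MTh(V),\qquad [f]\otimes\varphi\mapsto\Theta_{f,\varphi}. \]
For an integral lattice $L$ it restricts to an isomorphism $\St(V)\otimes\CC[L^*/L]\cong\MTh(L)$. Thus the functions $\Theta_{f,\la}:=\Theta_{f,1_{\la+L}}$ form a basis of $\MTh(L)$, where $\la\in L^*/L$ and $f$ runs over the frames adapted to a fixed chamber, up to rescaling.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{tB}
A theta quotient $F$ satisfies $DF=0$ if and only if there is an orthogonal decomposition $V=V_1\oplus\dots\oplus V_k$ such that
\[ F(\tau,z_1+\dots+z_k)=\mathrm{const}\cdot F_1(\tau,z_1)\cdots F_k(\tau,z_k), \]
where each $F_j\in\MTh(V_j)$ is a conjugate of the superdenominator of an affine Lie algebra or superalgebra from Example \ref{x3}. One can take the latter to be untwisted, or $E_6^{(2)}$, $D_4^{(3)}$, or $s\ell_{2m|2n}^{(2)}$.
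\end{theorem}

\begin{theorem}\label{tC}
\begin{enumerate}
\item[(a)] Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For an even lattice $L$, a frame $f$ and $\la\in L^*/L$ one has
\[ \Theta_{f,\la}|_S=\frac{e^{-\pi i(\ell-2r)/4}}{|L^*/L|^{1/2}}\sum_{\mu\in L^*/L}e^{-2\pi i(\la|\mu)}\Theta_{f,\mu},\qquad \Theta_{f,\la}|_T=e^{\pi i|\la|^2}\Theta_{f,\la}. \]
\item[(b)] One has $\MTh(V)\subset\Mock(V)$. For $F\in\Mock(V)$, and more generally for any periodic meromorphic solution of $DF=0$, the following are equivalent:
\begin{enumerate}
\item[(i)] $F\in\MTh(V)$;
\item[(ii)] $F|_A\in\CC F$ for all $A$ in a subgroup of finite index of $SL_2(\ZZ)$;
\item[(iii)] $F|_A$ is periodic for some $A\in SL_2(\ZZ)$ that is not upper triangular.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark}
For $r=0$, Theorem \ref{tA} says that meromorphic theta functions are holomorphic and are the usual ones. For $r=1$, the module $\St(V)$ consists of the combinations of isotropic lines with zero sum of coefficients, and the theorem says that the series of \cite{GZ} span $\MTh(V)$. If $V$ is a hyperbolic plane, then $\dim\MTh(L)=|L^*/L|$. In this case Theorem \ref{tB} leaves only $\widehat{s\ell}_{2|1}$ and $\widehat\osp_{3|2}$, the two superalgebras found in \cite[Theorem 2.3]{KW3}.
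\end{remark}

\begin{remark}
The equation $DF=0$ alone does not make the poles linear or simple. If $\be_1,\be_2$ span an isotropic plane, then $D$ annihilates every meromorphic function of $(\be_1|z)$ and $(\be_2|z)$.
\end{remark}

\begin{remark}
By Theorems \ref{tA} and \ref{tC}, every modular combination of mock theta functions is a linear combination of translates of the products (\ref{e2.4}). In this sense the denominator identity (\ref{e0.2}) of $\widehat{s\ell}_{2|1}$ accounts for all of them. For example, the superdenominator of $\widehat{s\ell}_{3|1}$ expands as
\[ \frac{i\vt'(0)}{2\pi}\,\frac{\prod_{j<k}\vt(x_j-x_k)}{\vt(x_1)\vt(x_2)\vt(x_3)}
=K(\tau,x_1,-2x_3)\,\vt(x_2-x_1-x_3)-K(\tau,x_2,-2x_3)\,\vt(x_1-x_2-x_3). \]
\end{remark}

\begin{remark}
Functions of degree zero are outside our setting (see Remark \ref{r1.2}). This is why the superalgebras with zero dual Coxeter number, such as $D(2,1;a)$, are absent from Theorem \ref{tB}. We also do not discuss the non-holomorphic modifications.
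\end{remark}

Theorem \ref{tC} follows quickly from Theorem \ref{tA}, so we prove it first.

\begin{proof}[Proof of Theorem \ref{tC}]
(a) The formula for $T$ is clear from (\ref{e2.2}). Given $\varphi\in\cS(V)$, choose an integral lattice $L$ such that $\varphi$ is $L$-periodic and supported on $L^*$. Put
\[ \widehat\varphi(\mu)=|L^*/L|^{-1/2}\sum_{\la\in L^*/L}\varphi(\la)e^{-2\pi i(\la|\mu)}\quad(\mu\in L^*),\qquad \widehat\varphi(\mu)=0\quad(\mu\notin L^*). \]
This does not depend on $L$. We have to show that $\Theta_{f,\varphi}|_S=e^{-\pi i(\ell-2r)/4}\Theta_{f,\widehat\varphi}$. One has $\widehat{p_\ga\varphi}=t_\ga\widehat\varphi$ and $\widehat{t_\ga\varphi}=p_{-\ga}\widehat\varphi$. So by (\ref{e1.3}) and (\ref{e2.3}) it is enough to treat $\varphi=1_{L_f}$ with $M$ integral. This case follows from (\ref{e2.4}), the equality $K|_S=K$, and the transformation formula for ordinary theta functions \cite[Theorem 13.5]{K}.

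(b) A product of mock theta functions of two orthogonal summands of $V$ is a mock theta function of their sum. Hence (\ref{e0.2}), (\ref{e2.4}) and Theorem \ref{tA} give $\MTh(V)\subset\Mock(V)$.

Every lattice contains an even one. The matrices in (a) define the Weil representation of $L^*/L$, which has finite image. So (i) implies (ii) by Theorem \ref{tA}. Clearly (ii) implies (iii). If (iii) holds, then by (\ref{e1.3}) we have $t_{-c\ga}F=F$ for all $\ga$ in a sufficiently small lattice. Since $c\neq0$, this gives (i).
\end{proof}

\section{Proof of Theorems \ref{tA} and \ref{tB}}
The first three lemmas describe the singularities of a meromorphic theta function.

\begin{lemma}\label{L1}
Let $F\in\MTh(L)$. Every component of the polar divisor of $F$ is a hyperplane $(\be|z)=s$ with $\be\in L$ primitive and isotropic, and $s\in\La_0$. Only finitely many $\be$ occur.
\end{lemma}

\begin{lemma}\label{L2}
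Let $0\neq F\in\MTh(V)$ and $0\neq\be\in V$, and let $n$ be the order of $F$ along the hyperplane $(\be|z)=0$.
\begin{enumerate}
\item[(a)] If $|\be|^2=0$, then $n=0$ or $n=-1$. Moreover, let $\be'$ be isotropic with $(\be|\be')=1$, let $H=\QQ\be+\QQ\be'$, and write $z=y\be+x\be'+z''$ with $z''\perp H$. Then the residue of $F$ at $x=0$ does not depend on $y$ and lies in $\MTh(H^\perp)$.
\item[(b)] If $|\be|^2\neq0$, then $n=0$ or $n=1$. If $n=1$, then $F$ changes sign under the reflection $\sigma_\be$ in this hyperplane.
\end{enumerate}
\end{lemma}

By passing to a translate of $F$ one can apply Lemma \ref{L2} to any rational hyperplane.

\begin{lemma}\label{L3}
Let $\Gamma\subset V$ be an isotropic line. Every $F\in\MTh(V)$ is a finite sum of products $K'R$, where $K'$ is a translate of Kronecker's function on a hyperbolic plane $H\supset\Gamma$ and $R\in\MTh(H^\perp)$. The plane $H$ may vary from term to term.
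\end{lemma}

For Theorem \ref{tB} we need some more terms. Given a set of rational hyperplanes and $\al\in V\setminus0$, let $S_\al$ be the set of $s\in\EE$ for which the hyperplane $(\al|z)=s$ belongs to it. Thus $S_{k\al}=kS_\al$. We call $\al$ a \emph{normal} if $S_\al\neq\emptyset$. The set is an \emph{arrangement} if the normals lie on finitely many lines and span $V$, and each $S_\al$ is a finite union of cosets of a lattice in $\EE$. We denote by $\dens S_\al$ the density of $S_\al$, normalized by $\dens\La_0=1$.

The hyperplanes with isotropic normal are called \emph{poles} and the others \emph{mirrors}. We view an arrangement as a divisor, with multiplicity $\ep_\al=-1$ for poles and $\ep_\al=1$ for mirrors. It is \emph{irreducible} if its normals cannot be split into two non-empty orthogonal subsets. Writing $\al^\vee=2\al/|\al|^2$, consider the following properties:
\begin{enumerate}
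\item[(P1)] $S_{\sigma_\al\ga}=S_\ga-(\ga|\al^\vee)s$ whenever $|\al|^2\neq0$, $s\in S_\al$ and $\ga\in V\setminus0$;
\item[(P2)] if a pole and another hyperplane of the arrangement have non-orthogonal normals, then their intersection lies on exactly two poles and exactly one mirror;
\item[(P3)] $|z|^2=\sum_\al\ep_\al\dens(S_\al)\,(\al|z)^2$, with one $\al$ taken from each line of normals.
\end{enumerate}

\begin{lemma}\label{L4}
Let $F$ be a theta quotient with $DF=0$. Then $F\in\MTh(V)$, and the divisor of $F$ is an arrangement satisfying (P1)--(P3).
\end{lemma}

\begin{lemma}\label{L5}
An irreducible arrangement satisfying (P1)--(P3) is the divisor of an element of $\MTh(V)$ conjugate to one of the superdenominators in Example \ref{x3} (a)--(c).
\end{lemma}

\begin{proof}[Proof of Theorem \ref{tA}]
We first prove (a), together with the following claim in case (b): for any chamber $C$, the space $\MTh(V)$ is spanned by the $\Theta_{f,\varphi}$ with $f$ adapted to $C$. We use induction on $\ell$. For $V=0$ the space consists of the constants.

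Suppose that $V$ has no isotropic line. Then any $F\in\MTh(L)$ is holomorphic by Lemma \ref{L1}. If $r>0$, then $F=0$ by Remark \ref{r1.3}, applied to $\ga\in L$ with $|\ga|^2<0$. If $r=0$, then (i) and (iii) give $F=\sum_{v\in L^*}\varphi(v)e_v$, and (ii) shows that $\varphi$ is $L$-periodic.

If $V$ has an isotropic line, we apply Lemma \ref{L3}. Each $H^\perp$ has signature $(\ell-r-1,r-1)$. In case (a) it has no isotropic subspace of dimension $r-1$, so $\MTh(H^\perp)=0$ and $F=0$. In case (b) let $C=(\Gamma_i)$ and take $\Gamma=\Gamma_1$. Then $\Gamma_i=\Gamma_1\oplus(\Gamma_i\cap H^\perp)$, and the subspaces $\Gamma_i\cap H^\perp$, $i\geq2$, form a chamber of $H^\perp$. By (\ref{e2.3}) and (\ref{e2.4}), $K'$ is a series (\ref{e2.2}) for $H$. The product of series (\ref{e2.2}) for $H$ and $H^\perp$ is such a series for $V$. So the claim follows from the claim for $H^\perp$.

Let $\cW$ be the span of the functions $w_f$ for all frames $f$, where two functions are identified if they agree off a finite union of hyperplanes. Formula (\ref{e2.2}) defines a linear map
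\begin{equation}\label{e3.1}
\cW\otimes\cS(V)\to\MTh(V).
\end{equation}
Suppose that $\sum_jw_j\otimes\varphi_j$ is in its kernel. Fix $\tau$, and fix $\xi=\Im z/\Im\tau$ outside all rational affine hyperplanes. The series is then an absolutely convergent Fourier series in $\Re z$, so $\sum_j\varphi_j(v)w_j(v+\xi)=0$ for all $v\in V$. As such $\xi$ are dense, $\sum_j\varphi_j(v)w_j=0$ in $\cW$ for each $v$. Hence (\ref{e3.1}) is injective. By the claim it is bijective, and $\cW$ is spanned by the $w_f$ with $f$ adapted to $C$.

It remains to identify $\cW$ with $\St(V)$. For an isotropic vector $\ga\neq0$ and $w\in\cW$, let $J_\ga w$ be the jump of $w$ across the hyperplane $\ga^\perp$ in the direction in which $(\ga|\cdot)$ increases. By (\ref{e2.1}), $J_\ga w_f=0$ unless $\ga$ is proportional to a vector of $f$. If $\ga$ is $\be_i$ or $\be_i'$, then $J_\ga w_f=w_{f'}$, where $f'$ is the frame of $\ga^\perp/\QQ\ga$ formed by the other $r-1$ pairs. So the jumps can be iterated.

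For a chamber $(\Gamma_i)$ choose a positively oriented basis $\ga_1,\dots,\ga_r$ of $\Gamma_r$ with $\ga_i\in\Gamma_i$. The number $J_{\ga_r}\cdots J_{\ga_1}w$ does not depend on this choice. Taking these numbers as coefficients, we get a linear map $J$ from $\cW$ to combinations of chambers, and $Jw_f=[f]$ by (\ref{e2.5}). Thus $J$ maps the spanning family of $\cW$ found above to the Solomon--Tits basis of $\St(V)$, and so it is an isomorphism $\cW\to\St(V)$.

Finally, by (\ref{e2.3}) the subspace $\MTh(L)$ corresponds to those $\varphi$ that are fixed by all $p_\al$ and $t_\al$ with $\al\in L$. These are the functions on $L^*/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
A product of solutions of $DF=0$ on orthogonal summands is a solution, so the condition is sufficient.

Conversely, let $DF=0$. By Lemma \ref{L4} the divisor of $F$ is an arrangement with properties (P1)--(P3). Split its normals into the connected components of the relation of non-orthogonality, and let $V_j$ be their spans. These are mutually orthogonal and span $V$. So they are non-degenerate and their sum is direct. On each $V_j$ we get an irreducible arrangement satisfying (P1)--(P3). By Lemma \ref{L5} it is the divisor of a function $F_j\in\MTh(V_j)$ of the required kind.

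The ratio of $F$ and $\prod_jF_j$ is holomorphic on $X$ and is invariant under $L+\tau L$ for some lattice $L$. So it depends only on $\tau$. Since $D$ annihilates both functions, the ratio is constant.
\end{proof}

\section{Proof of Lemmas \ref{L1}--\ref{L5}}
We begin with a fact about abelian varieties.

\begin{lemma}\label{L6}
Let $\tau$ be a point of the upper half-plane that is not quadratic over $\QQ$. Let $U\subset V$ be a subspace, and let $\nu\in\CC U$ lie in $\CC U'$ for no proper subspace $U'$ of $U$. Suppose that $Y$ is a closed analytic subset of $z+\CC U$, invariant under $(U\cap L)+\tau(U\cap L)$ and containing a line with direction $\nu$. Then $Y=z+\CC U$.
\end{lemma}

\begin{proof}
The quotient of $\CC U$ by this lattice is a power of an elliptic curve without complex multiplication. So its abelian subvarieties are the images of the spaces $\CC U'$ with $U'\subset U$. The Zariski closure of the image of $\CC\nu$ is an abelian subvariety, hence it is the whole quotient. The image of $Y$ is Zariski closed by Chow's theorem.
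\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L1}.}]
Let $Z$ be a component of the polar divisor, of order $n\geq1$. It is not a fibre $\tau=\tau_0$, since there $\partial F/\partial\tau$ would have a pole of order $n+1$, and $\nabla^2F$ one of order at most $n$. So $\tau$ is not constant on $Z$.

Choose a small connected open set $Z'$ of smooth points of $Z$, on which $\tau$ is a submersion and which meets no other component of the divisor of $F$. Near $Z'$ we can write $F=\phi^{-n}$, where $\phi$ is holomorphic and $\nabla\phi\neq0$. We say that something holds at a \emph{very general} point of $Z'$ if it holds outside a countable union of proper analytic subsets.

\emph{Step 1: $Z$ is ruled by lines.} The equation $DF=0$ reads
\[ (n+1)|\nabla\phi|^2=\phi\,\Big(\nabla^2\phi-4\pi i\frac{\partial\phi}{\partial\tau}\Big). \]
So $|\nabla\phi|^2=2h\phi$ with $h$ holomorphic, and the vector field $\nabla\phi$ is tangent to $Z'$. Its derivative along itself is $\frac12\nabla|\nabla\phi|^2$, which equals $h\nabla\phi$ on $Z'$. Hence its integral curves in $Z'$ are pieces of straight lines. Since $Z$ is closed and analytic, it contains the whole line through each point $P\in Z'$ with direction $\nabla\phi(P)$.

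\emph{Step 2: the directions lie in a rational isotropic subspace.} Let $U\subset V$ be the smallest subspace such that $\nabla\phi(P)\in\CC U$ for all $P\in Z'$. It is non-zero, and it does not change when $Z'$ is shrunk. At a very general point $P=(\tau,z)$, the number $\tau$ and the vector $\nu=\nabla\phi(P)$ satisfy the assumptions of Lemma \ref{L6}. The polar set of $F$ is invariant under $L+\tau L$. By Step 1 and Lemma \ref{L6} it therefore contains $\{\tau\}\times(z+\CC U)$. Near $P$ this set is given by $\phi=0$, so $(\nu|U)=0$. Thus $\nu\in\CC(U\cap U^\perp)$, and we conclude that $U\subset U^\perp$.

\emph{Step 3: the leading coefficient.} Let $\be_1,\dots,\be_k$ be a basis of $U\cap L$, and put $x_j=(\be_j|z)$. The vectors of $U^\perp$ are tangent to $Z'$. So, after shrinking, $Z'$ is given by an equation $\psi(\tau,x_1,\dots,x_k)=0$. Here $\psi$ is holomorphic on a small open subset of $\CC^{k+1}$, its zero set is connected, and $\nabla\psi\neq0$. Let $Y\subset X$ be the full preimage of this zero set. It is a connected manifold that contains an open piece of $Z$. Hence $Y\subset Z$, and $R=(\psi^nF)|_Y$ is a non-zero meromorphic function on $Y$.

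As $U$ is isotropic, $|\nabla\psi|^2$ and $\nabla^2\psi$ vanish identically. So for $G=\psi^nF$ we have
\[ 0=\psi^{n+1}DF=\psi\,DG-n\Big(4\pi i\frac{\partial\psi}{\partial\tau}\,G-2(\nabla\psi|\nabla G)\Big). \]
Restricting to $Y$, we obtain
\begin{equation}\label{e4.1}
\partial_{\nabla\psi}R=2\pi i\frac{\partial\psi}{\partial\tau}\,R.
\end{equation}

\emph{Step 4: conclusion.} Let $P=(\tau,z)\in Z'$ be very general. The affine space $\{\tau\}\times(z+\CC U)$ lies in $Y$, and the functions $x_j$, $\nabla\psi$ and $\partial\psi/\partial\tau$ are constant on it. Since $R$ is holomorphic and non-zero at $P$, it restricts to a non-zero meromorphic function on this space. For $\be\in U\cap L$ this function is invariant under the shift by $\be$, and it is multiplied by the constant $e^{-2\pi i(\be|z)}$ under the shift by $\tau\be$.

By (\ref{e4.1}) its divisor is invariant under $\CC\nabla\psi=\CC\nu$. So the divisor is empty by Lemma \ref{L6}. In particular $s\mapsto R(\tau,z+s\be_1)$ is entire, and as in Remark \ref{r1.3} we get $x_1(P)\in\ZZ\tau+\ZZ$. By Baire's theorem, one of the countably many equations $x_1=s$, $s\in\La_0$, holds identically on $Z'$. So $Z$ is this hyperplane.

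The polar divisor is locally finite and invariant under $L+\tau L$. Hence it has finitely many components modulo this group, and only finitely many $\be$ occur.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L2}.}]
(a) Let $F\in\MTh(L)$. Rescaling $\be$ and $\be'$, we may assume that $\be\in L$. Expand $F=\sum_{j\geq n}R_jx^j$, where the $R_j(\tau,y,z'')$ are meromorphic and $R_n\neq0$. If $D''$ is the operator (\ref{e1.1}) for $H^\perp$, then $D=D''-2\partial_x\partial_y$, and therefore
\begin{equation}\label{e4.2}
2(j+1)\,\partial_yR_{j+1}=D''R_j\quad\text{for all }j.
\end{equation}
The function $F$ is invariant under $y\mapsto y+1$ and is multiplied by $e^{-2\pi ix}$ under $y\mapsto y+\tau$. Hence
\begin{equation}\label{e4.3}
R_{n+1}(y+1)=R_{n+1}(y),\qquad R_{n+1}(y+\tau)=R_{n+1}(y)-2\pi iR_n(y).
\end{equation}
If $n\neq0$, then (\ref{e4.2}) for $j=n-1$ shows that $R_n$ does not depend on $y$. If also $n\neq-1$, then (\ref{e4.2}) for $j=n$ shows that $R_{n+1}$ is affine in $y$. Together with (\ref{e4.3}) this gives $R_n=0$, a contradiction. So $n\in\{0,-1\}$.

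For $j=-2$ and $j=-1$, equation (\ref{e4.2}) gives $\partial_yR_{-1}=0$ and $D''R_{-1}=0$. The residue $R_{-1}$ inherits (i) and (ii) for the lattice $L\cap H^\perp$.

(b) Put $x=(\be|z)$. If a solution of $DF=0$ has leading term $Rx^n$, then the coefficient of $x^{n-2}$ in the equation gives $n(n-1)=0$. If $n=1$, then $F+F\circ\sigma_\be$ is a solution that is even in $x$ and vanishes at $x=0$. So it vanishes to order at least $2$, and hence it is zero.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L3}.}]
Let $F\in\MTh(L)$ and choose $0\neq\be'\in\Gamma\cap L$. For $s=a\tau+b\in\EE$ put $h_s=t_{a\be'}p_{b\be'}$. Since $\be'$ is isotropic, this is an action of the group $\EE$. The subgroup $\La_0$ fixes $F$.

By Lemma \ref{L1}, each pole of $F$ whose normal is not orthogonal to $\be'$ can be written uniquely as $(\be|z)=s$ with $|\be|^2=0$ and $(\be|\be')=1$. These poles fall into finitely many classes $(\be,s+\La_0)$.

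Take one of them, and let $H=\QQ\be+\QQ\be'$, with $x$, $y$ and $K$ as in Example \ref{x2}. By Lemma \ref{L2}(a) there is $R\in\MTh(H^\perp)$ such that $h_sF-KR$ has no pole along $x=0$. Then $F-(h_{-s}K)R$ has no pole along $x=s$. Being fixed by $\La_0$, it has no pole along any of the hyperplanes $x\in s+\La_0$. The other poles of $(h_{-s}K)R$ have their normals in $\Gamma$ or, by Lemma \ref{L1}, in $H^\perp$. These normals are orthogonal to $\be'$.

Subtract one such term from $F$ for each class. The remainder is fixed by $p_{\be'}$ and $t_{\be'}$, and all its poles have normals orthogonal to $\be'$. So it is entire on a generic line with direction $\be'$. By Remark \ref{r1.3} it is zero.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L4}.}]
By the elliptic transformation properties of $\vt$, for all $\ga$ in a sufficiently small lattice we have $p_\ga F=F$ and $t_\ga F=q^ce^{2\pi i(\mu|z)}F$, with $c\in\QQ$ and $\mu\in V$ depending on $\ga$. Applying $D$ to the second equality, we find that $\partial_\mu F$ is a constant multiple of $F$. So the divisor of $F$ is invariant under $\CC\mu$. Since its normals span $V$, we get $\mu=0$, and then $D(q^cF)=0$ gives $c=0$. Thus $F\in\MTh(V)$.

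The divisor contains no fibre $\tau=\tau_0$, as one sees by comparing the orders of $\partial F/\partial\tau$ and $\nabla^2F$ there. By (\ref{e1.4}) and Lemma \ref{L2} it is an arrangement, with the multiplicities $\ep_\al$. By Lemma \ref{L2}(b) it is invariant under the reflection $z\mapsto z-((\al|z)-s)\al^\vee$ in each mirror. This is (P1).

Let $P$ be a pole with normal $\be$. Let $\Sigma$ be its intersection with a hyperplane of the arrangement whose normal $\ga$ satisfies $(\be|\ga)\neq0$. By Lemma \ref{L2}(a), the divisor of the residue of $F$ on $P$ is invariant under $\CC\be$, while $\Sigma$ is not. So the residue has order zero along $\Sigma$. This means that the number of mirrors containing $\Sigma$ equals the number of poles other than $P$ containing $\Sigma$. This number is positive by the choice of $\Sigma$. It is at most $1$, because the plane $\QQ\be+\QQ\ga$ has only two isotropic lines. This proves (P2).

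Let $\ga$ lie in a lattice for which (i) and (ii) hold, and count the zeros and poles of $F$ on a generic line with direction $\ga$. The hyperplanes with normal $\al$ contribute $\dens(S_\al)(\al|\ga)^2$ points to a period parallelogram. So (P3) follows from Remark \ref{r1.3}.
\end{proof}

For the last lemma we recall Serganova's theorem (\cite{S}; see also \cite{GSh}). A finite set $\Delta=-\Delta\subset\fh\setminus0$ that spans $\fh$ is a \emph{weak generalized root system} if for all $\al,\ga\in\Delta$:
\begin{enumerate}
\item[(R1)] if $|\al|^2\neq0$, then $(\ga|\al^\vee)\in\ZZ$ and $\sigma_\al\ga\in\Delta$;
\item[(R2)] if $|\al|^2=0$ and $(\al|\ga)\neq0$, then $\ga+\al\in\Delta$ or $\ga-\al\in\Delta$.
\end{enumerate}
The theorem says that, up to rescaling the form, an irreducible such system with an isotropic root is one of the following:
\begin{enumerate}
\item[(A)] the root system of $s\ell_{m|n}$ with $m>n\geq1$, or of $ps\ell_{n|n}$ with $n\geq3$;
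\item[(B)] a system in a space with an orthogonal basis $\ep_1,\dots,\ep_m,\delta_1,\dots,\delta_n$, where $m,n\geq1$ and $|\ep_i|^2=-|\delta_j|^2$, consisting of the vectors $\pm\ep_i\pm\delta_j$, the vectors $\pm\ep_i\pm\ep_j$ and $\pm\delta_i\pm\delta_j$ for $i<j$, and some multiples of the $\ep_i$ and $\delta_j$;
\item[(E)] the root system of $D(2,1;a)$, $F(4)$ or $G(3)$.
\end{enumerate}
Case (B) comprises the orthosymplectic root systems and the systems $C(m,n)$ and $BC(m,n)$. The system of $ps\ell_{2|2}$ is $C(1,1)$.

\begin{proof}[\textbf{Proof of Lemma \ref{L5}.}]
It is enough to bring the arrangement to one of the divisors of Example \ref{x3} by a linear change of coordinates, a shift of the origin, and an element of $GL_2^+(\QQ)$. Indeed, the corresponding conjugate of $\widehat R$ is then a meromorphic theta function for some form on $V$. By the count of zeros and poles in the previous proof, that form is given by the right side of (P3). So it is our form.

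Note also that it is enough to reach some divisor $\cD(m,n;J)$ with $m+n\geq2$. The group $SL_2(\ZZ)$ and the shifts of all coordinates by a common half-period induce all permutations of the four cosets of $\La_0$ in $\frac12\La_0$. So only $|J|$ matters. Exchanging the $u_i$ with the $v_j$ replaces $|J|$ by $4-|J|$. Finally, (P3) gives
\[ |z|^2=(2m-2n-2+|J|)\Big(\sum u_i^2-\sum v_j^2\Big), \]
so the first factor is non-zero. This leaves only the cases listed in Example \ref{x3}(c).

\emph{Step 1: generalities.} Let $W$ be the group generated by the $\sigma_\al$ for the non-isotropic normals $\al$. By (P1), $S_{w\ga}$ is a translate of $S_\ga$ for $w\in W$. Comparing densities, we see that an element of $W$ that preserves a line of normals acts on it by $\pm1$. So $W$ is finite.

For a normal $\ga$ let $P_\ga\subset\EE$ be the group of periods of $S_\ga$, and let $T_\ga$ be the group generated by the differences of elements of $S_\ga$. These are lattices, and $P_\ga\subset T_\ga$. By (P1),
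\begin{equation}\label{e4.4}
(\ga|\al^\vee)\,T_\al\subset P_\ga\qquad\text{for all normals $\al,\ga$ with }|\al|^2\neq0.
\end{equation}
Take $\ga=\al$. We find that $S_\al$ consists of three or four of the four cosets of $2T_\al$ in a coset of $T_\al$. In these two cases $P_\al=2T_\al$ and $P_\al=T_\al$ respectively.

\emph{Step 2: arrangements without poles.} By (P3) the form is positive definite. The finite rational reflection group $W$ is the Weyl group of an irreducible reduced root system, which we may take not of type $C_m$, $m\geq3$. The normals are the multiples of the roots. If $\ell=1$, the two cases of Step 1 give $\widehat\osp_{1|2}$ and $\widehat{s\ell}_2$. Let $\ell\geq2$.

Choose a mirror for each simple root and move the origin to their intersection. By (P1), $S_\al$ then contains $0$ and depends only on the length of the root $\al$. If $\al$ lies in a subsystem of type $A_2$, then $S_\al=T_\al$ by (\ref{e4.4}). This settles the simply laced case.

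Otherwise let $\al$ be a long root and $\ga$ a short one, with $|\al|^2=\kappa|\ga|^2$. Then (\ref{e4.4}) gives
\begin{equation}\label{e4.5}
\kappa T_\ga\subset P_\al\subset T_\al\subset P_\ga\subset T_\ga.
\end{equation}
For $F_4$ and $G_2$ both $S_\al$ and $S_\ga$ are lattices, and the index of $T_\al$ in $T_\ga$ is $1$, $\kappa$ or $\kappa^2$. Index $1$ is the untwisted case. So is index $\kappa^2$, after the long roots are divided by $\kappa$. Index $\kappa$ gives Example \ref{x3}(b).

For $B_m$, suppose first that $S_\al$ is a lattice, as it is for $m\geq3$. Taking it to be $\La_0$, we see from (\ref{e4.5}) that the arrangement is $\cD(m,0;S_\ga)$. If $m=2$ and $S_\al$ is not a lattice, then $P_\al=2T_\al$, and (\ref{e4.5}) gives $P_\ga=T_\ga$. So $S_\ga$ is a lattice, and dividing the long roots by $2$ returns us to the previous case.

From now on we assume that there are poles.

\emph{Step 3: the isotropic normals.} Let $\be$ be an isotropic normal and $\ga$ a normal with $(\be|\ga)\neq0$. We call $H=\QQ\be+\QQ\ga$ a \emph{special plane}. By (P2) both isotropic lines of $H$ consist of normals, and a reflection from $W$ exchanges them.

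Let $\mathcal B$ be a connected component of the set of isotropic lines of normals, for the relation of non-orthogonality. By what was just said, each normal either lies in the span of $\mathcal B$ or is orthogonal to it. No normal does both, since it would then be orthogonal to $V$. By irreducibility, no normal is orthogonal to $\mathcal B$. Hence $W$ is transitive on the isotropic lines of normals, and every normal lies in a special plane.

Fix an isotropic normal $\be$ and put $\Delta_1=\pm W\be$. This set has exactly two vectors on each isotropic line of normals. The lattice $\La=P_\be$ is the same for all $\be\in\Delta_1$. If a special plane is spanned by $\be,\be'\in\Delta_1$, then the reflection in a non-isotropic normal of this plane takes $\be$ to $\pm\be'$. So this normal is proportional to $\be\mp\be'$.

\emph{Step 4: each $S_\be$, $\be\in\Delta_1$, is one coset of $\La$.} Let $H$ be a special plane, spanned by $\be,\be'\in\Delta_1$, and fix $s'\in S_{\be'}$. Applying (P2) to the pole $(\be'|z)=s'$, we get
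\begin{equation}\label{e4.6}
S_\be=S^+\sqcup S^-,\qquad\text{where } S^\pm=S_{\be\pm\be'}\mp s'.
\end{equation}
For $s\in S^\pm$, property (P1) with $\al=\be\pm\be'$ gives $S_\be-s=\mp(S_{\be'}-s')$. Hence each of the sets $S^\pm$ lies in a single coset of $\La$.

Suppose that $S_\be$ is not one coset. Then $S^+$ and $S^-$ are both full cosets, for every special plane $H$ containing $\be$. In the coordinates $x=(\be|z)$, $y=(\be'|z)$, the normals in $H$ then contribute to the right side of (P3) the quadratic form
\[ \dens(\La)\big((x+y)^2+(x-y)^2-2x^2-2y^2\big)=0. \]
Every normal not orthogonal to $\be$ lies in exactly one such plane. Polarizing (P3), we get $(\be|z)=0$ for all $z$, which is absurd.

Now move the origin so that $S_\be=S_{\be'}=\La$. Using (\ref{e4.6}) for $s'=0$, and then for all $s'\in\La$, we obtain
\begin{equation}\label{e4.7}
S_{\be+\be'}\sqcup S_{\be-\be'}=\La,\quad\text{and both sets are unions of cosets of }2\La.
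\end{equation}
Changing the sign of $\be'$ if necessary, we may assume that the numbers of these cosets are $(4,0)$, $(3,1)$ or $(2,2)$. We call this pair the \emph{type} of $H$.

\emph{Step 5: the root system.} On each non-isotropic line of normals there is a vector $\al$, unique up to sign, such that $T_\al$ lies in $\La$ but not in $N\La$ for any integer $N>1$. Let $\Delta$ consist of $\Delta_1$, these vectors $\pm\al$, and the vectors $\pm\al/2$ for those of them with $P_\al=2T_\al$. By (\ref{e4.7}), the elements of $\Delta$ in a special plane are, up to sign, the following:
\[
\begin{array}{ll}
\text{type }(4,0):&\be,\ \be',\ \be+\be';\\[2pt]
\text{type }(3,1):&\be,\ \be',\ \be+\be',\ \frac12(\be+\be'),\ \frac12(\be-\be');\\[2pt]
\text{type }(2,2):&\be,\ \be',\ \be+\be',\ \be-\be'.
\end{array}
\]
So (R2) holds. The set $\Delta$ is $W$-invariant, and $P_\ga\subset\La$ for every $\ga\in\Delta$. Hence (\ref{e4.4}) and the normalization of $\al$ give $(\ga|\al^\vee)\in\ZZ$, and (R1) holds. Thus $\Delta$ is one of the systems (A), (B), (E).

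If $\Delta$ is of type (A), $D(2,1;a)$ or $F(4)$, then no two non-orthogonal isotropic roots have both their sum and their difference proportional to roots. So all special planes have type $(4,0)$, and $S_\ga$ is a coset of $\La$ for every $\ga\in\Delta$. The right side of (P3) is then proportional to the Killing form. This rules out $ps\ell_{n|n}$ and $D(2,1;a)$, whose Killing forms vanish.

\emph{Step 6: the shifts.} In each remaining case, $W$ has a reflection subgroup of rank $\ell-1$ that is transitive on the lines of $\Delta_1$, and whose simple roots together with one $\be\in\Delta_1$ form a basis of $V$. It has type $A_{m-1}\times A_{n-1}$ for $s\ell_{m|n}$, type $B_3$ for $F(4)$, and type $G_2$ for $G(3)$. In case (B) the special plane spanned by $\ep_1\pm\delta_1$ shows that $\ep_1$ or $\delta_1$ is a normal, say $\ep_1$. Then we take $B_m\times A_{n-1}$.

Choose a hyperplane of the arrangement for each vector of this basis, and move the origin to their intersection. By (P1), $S_\be=\La$ for all $\be\in\Delta_1$. So (\ref{e4.7}) now holds in all special planes at once. We may also assume that $\La=\La_0$.

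For $s\ell_{m|n}$ and $F(4)$ we get $S_\ga=\La_0$ for all $\ga\in\Delta$. This is the divisor of Example \ref{x3}(a).

For $G(3)$ the isotropic roots are $\pm\delta\pm\ep_i$, where the $\pm\ep_i$ are the short roots of $G_2$. Each root of $G_2$ lies in a plane spanned by $\delta+\ep_i$ and $\delta\pm\ep_j$ with $i\neq j$, and these planes have type $(4,0)$. So $S_\ga=\La_0$ for all roots $\ga$ of $G_2$. Then (\ref{e4.7}) for the plane spanned by $\delta\pm\ep_1$ gives $S_{2\delta}=\La_0\setminus2\La_0$. These are the zeros of $\vt(2\delta(z))/\vt(\delta(z))$, and again we have the divisor of Example \ref{x3}(a).

In case (B), each of the roots $\ep_i\pm\ep_j$ and $\delta_i\pm\delta_j$ lies in a plane of type $(4,0)$, so $S_\ga=\La_0$ for these roots. For all $i$ and $j$, (\ref{e4.7}) for the plane spanned by $\ep_i\pm\delta_j$ shows that $S_{\ep_i}$ and $S_{\delta_j}$ are complementary unions of cosets of $\La_0$ in $\frac12\La_0$. Hence $J=S_{\ep_i}$ does not depend on $i$, and the arrangement is $\cD(m,n;J)$.
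\end{proof}

\end{document}
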